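\documentclass[11pt]{article}

\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HD}{\mathsf{HD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Nearly Tight Bounds on Weak Epsilon-Nets and\\ Hadwiger-Debrunner Numbers in Curved Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A weak $\eps$-net for a finite set $P$ is a set of points that meets every convex set containing an $\eps$ fraction of $P$. In the plane, the worst-case size of such a net is known to lie between $\Omega(\eps^{-1}\log\eps^{-1})$ and Rubin's bound $\eps^{-3/2-o(1)}$. For large $q$, the same gap separates the known bounds on the Hadwiger-Debrunner numbers $\HD_2(p,q)$.

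We close both gaps for geodesic convexity in Hadamard planes, the class of surfaces that contains the Euclidean and the hyperbolic plane. The worst-case exponent is exactly $3/2$. Every Hadamard plane has weak $\eps$-nets of size $\eps^{-3/2}\log^{O(1)}(2/\eps)$, and there is one in which $\Omega(\eps^{-3/2})$ points are needed for every $\eps$. Consequently, for $\log p\le q\le p/2$ the largest Hadwiger-Debrunner number of a Hadamard plane is $p+(p/q)^{3/2}$, up to polylogarithmic factors. The extremal metric is an arbitrarily small smooth perturbation of the hyperbolic one, whose weak net problem is identical to the Euclidean problem. Hence Rubin's exponent cannot be improved by any argument that tolerates such a perturbation. The exponent of the Euclidean plane itself remains open.
\end{abstract}

\section{Introduction}

\paragraph{The $(p,q)$ theorem and the Hadwiger-Debrunner numbers.}
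A family of at least $p$ sets has the \emph{$(p,q)$ property} if every $p$ of its members include $q$ with a common point. Hadwiger and Debrunner~\cite{HD57} asked whether, for $p\ge q\ge d+1$, every finite family of compact convex sets in $\R^d$ with this property can be pierced by a bounded number of points. Alon and Kleitman~\cite{AK} proved that it can. The best bound is denoted by $\HD_d(p,q)$.

In the plane, the first lower bound polynomially larger than $p$ was $\HD_2(p,q)\ge p^{1+\Omega(1/q)}$, due to Keller and Smorodinsky~\cite{KS}. After improvements by Roche-Newton~\cite{RN} and by Chen, Ge and Shu~\cite{CGS}, Keller~\cite{K1} recently reached $p^{\frac{q-1}{q-2}-o(1)}$ for every fixed $q$. The upper bound of Keller, Smorodinsky and Tardos~\cite{KST}, combined with a theorem of Rubin~\cite{Rubin}, is $p^{\frac32\cdot\frac{q-1}{q-2}+o(1)}$. As $q$ grows, the two exponents tend to $1$ and to $3/2$.

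\paragraph{Weak epsilon-nets in the plane.}
The source of this gap is another well-known problem. A \emph{weak $\eps$-net} for a finite set $P$ is a set of points, not necessarily from $P$, that meets every convex set containing at least $\eps|P|$ points of $P$. Let $f_d(\eps)$ be the least size that suffices for every $P\subset\R^d$. Then $\HD_d(p,q)\ge f_d(q/p)$, and the upper bound of~\cite{KST} is also expressed through $f_d$.

Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} showed that $f_2(\eps)=O(\eps^{-2})$, and Rubin~\cite{Rubin} lowered this to $O_\gamma(\eps^{-3/2-\gamma})$ for every $\gamma>0$. The lower bound of Bukh, Matou\v sek and Nivasch~\cite{BMN} is $\Omega(\eps^{-1}\log\eps^{-1})$. Bhore, Browne and Zheng~\cite{BBZ} have recently found polynomially superlinear lower bounds in every dimension $d\ge3$, but their construction does not reach the plane. There a nearly linear upper bound is still possible, and Keller~\cite{K1} points to it as the natural way to show that her bound on $\HD_2(p,q)$ is tight.

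\paragraph{Our results.}
A \emph{Hadamard plane} is a complete, simply connected Riemannian surface of non-positive curvature. Any two of its points are joined by a unique geodesic segment, and a set is \emph{convex} if it contains the segment between any two of its points. For such a surface $M$, define $f_M(\eps)$ and $\HD_M(p,q)$ as above. The Euclidean plane is one example. The hyperbolic plane is another, and it has the same function $f_M=f_2$, since its geodesics are straight in the Klein model.

We determine the worst case over this class.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(a)] There is a Hadamard plane $M_0$ such that $f_{M_0}(\eps)\ge \frac1{256}\,\eps^{-3/2}$ for all $0<\eps\le1$. Its metric is the hyperbolic metric multiplied by $e^{2u}$, where $u$ is smooth, is supported in any prescribed disc, and is arbitrarily small in any prescribed $C^k$ norm.
\item[(b)] Every Hadamard plane $M$ satisfies $f_M(\eps)=O\big(\eps^{-3/2}\log^{11}(2/\eps)\big)$, with an absolute implied constant.
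\end{enumerate}
\end{theorem}

To our knowledge, part (a) is the first polynomially superlinear lower bound on weak $\eps$-nets in dimension two. The curvature of $M_0$ is as close to $-1$ as we wish. By magnifying a small disc, one also obtains the same lower bound for metrics on the unit disc that are arbitrarily $C^k$-close to the Euclidean one. Part (b) recovers Rubin's exponent with a short proof that makes no use of straightness. We have not tried to optimize the power of the logarithm.

We do not determine the exponent of the Euclidean plane, which remains between $1$ and $3/2$. The theorem does show what an improvement of the upper bound would require. Radon's theorem, cuttings and crossing arguments are all available in $M_0$, so no combination of them can give an exponent below $3/2$. A proof would have to use a property of straight lines that is destroyed by an arbitrarily small smooth change of the metric.

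\paragraph{Connection to point-line incidences.}
The lower bound starts from Elekes' grid~\cite{Elekes}, which has $2m^3$ points and $m^3$ lines with $m$ points on each line. If the points on each line were in convex position, a convex set could keep most of them while avoiding any few. Bhore, Browne and Zheng~\cite{BBZ} achieve this by lifting the grid to a quadric in $\R^3$ or $\R^4$. We borrow from them both this starting point and the plan of the final count.

Our new idea is to stay in two dimensions and bend the geodesics near each line. Bending all lines by the same amount would be useless, since a point slightly below a grid point would lie deep inside the convex hulls of many lines. We therefore give every line its own scale, much smaller than all the previous ones. Then no point lies deep inside more than two hulls.

The upper bound follows Rubin~\cite{Rubin} in using cuttings to find a sparse graph with many edges along the boundary of each unpierced convex set. It follows~\cite{ABFK} in placing one-dimensional nets on vertical lines. The two are linked by a simple device: a boundary edge is turned into the convex set by a dyadic number of steps, and only logarithmically many values have to be tried.

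\paragraph{Application to the Hadwiger-Debrunner numbers.}
Theorem~\ref{thm:main} gives the following bounds.

\begin{theorem}\label{thm:hd}
Let $p\ge q\ge3$. The plane $M_0$ satisfies
\[
\HD_{M_0}(p,q)\ge\max\Big\{p-q+1,\ \tfrac1{256}\,(p/q)^{3/2}\Big\},
\]
and every Hadamard plane $M$ satisfies
\[
\HD_M(p,q)=O\Big(p+\big(p^{1+\frac1{q-2}}/q\big)^{3/2}\log^{11}p\Big).
\]
In particular, for $\log p\le q\le p/2$ both bounds equal $p+(p/q)^{3/2}$ up to a factor $O(\log^{11}p)$.
\end{theorem}

For fixed $q$ the worst-case exponent is thus $3/2+O(1/q)$ and at least $3/2$. So in $M_0$ the bound $p^{\frac{q-1}{q-2}}$ is polynomially far from the truth for every $q\ge5$. The theorem also bears on exact values. Keller~\cite{K2} proved that $\HD_2(p,q)=p-q+1$ for $q\ge p^{1/3+\gamma}$ and large $p$. In $M_0$ this equality fails whenever $3\le q\le p^{1/3}/41$.

\paragraph{Organization of the paper.}
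Section~\ref{sec:prelim} collects standard facts and constructs the sparse graph needed for the upper bound. Section~\ref{sec:main} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:hd}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and standard facts}

\paragraph{Hadamard planes.}
A \emph{line} is a complete geodesic. Two points lie on exactly one line, and each line splits the plane into two open convex half-planes. The convex hull of a finite set is a compact polygon, possibly degenerate. Any four points can be split into two parts with intersecting hulls (Radon's theorem). Hence a finite family of convex sets has a common point as soon as every three of them do (Helly's theorem). Balls and neighborhoods of convex sets are convex, and a non-empty compact convex set has a unique point nearest to any given point. See~\cite[Chapter~II.2]{BH} for the metric facts and~\cite{DGHPS} for convexity in planes with curved lines.

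\paragraph{Geodesic curvature.}
We sign the geodesic curvature of the boundary of a domain so that it is positive for discs. A domain whose boundary has non-negative curvature is locally convex. If a metric is multiplied by $e^{2u}$, the curvature $\kappa$ of the boundary becomes
\begin{equation}\label{eq:curv}
e^{-u}(\kappa+\partial_\nu u),
\end{equation}
where $\nu$ is the outward unit normal in the old metric. If $g_0$ is the hyperbolic metric, then $e^{2u}g_0$ has Gaussian curvature $-e^{-2u}(1+\Delta u)$. So it is a Hadamard metric whenever $u$ is compactly supported and $C^2$-small.

\paragraph{General position.}
For upper bounds on weak nets we may assume that no three points of $P$ are collinear. Indeed, move the points by at most $\delta$ into general position, take a net inside the hull of the new set, and pass to a convergent subsequence as $\delta\to0$. The hull of each moved subset lies in the $\delta$-neighborhood of the original hull, so the limit is a net for $P$. The same argument shows that $P$ may be a multiset.

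\paragraph{Verticals and heights.}
Given $P$, choose an open half-plane $W\supset P$ and a point $o$ on its boundary that lies on no line spanned by $P$. The rays from $o$ into $W$ are called \emph{verticals}. They are ordered from left to right, and each contains at most one point of $P$. The \emph{height} of a point is its distance from $o$.

A line avoiding $o$ meets a vertical at most once. If it misses the vertical, we say that its height there is $\infty$. Two such lines through a point $z\in W$ have the same weak order of heights on all verticals to the right of $z$. The boundary of a convex polygon in $W$ consists of an upper and a lower chain.

\paragraph{Strong epsilon-nets.}
We use the theorem of Haussler and Welzl~\cite{HW}: in a finite weighted set system of VC-dimension $D\ge1$, for $0<\eta\le1/2$, some $O(\frac D\eta\log\frac1\eta)$ elements meet all sets of relative weight at least $\eta$. By Radon's theorem, half-planes have VC-dimension at most $3$, so they cut $O(k^3)$ different subsets out of $k$ points. Bounded VC-dimension is preserved by taking a bounded number of intersections and by passing to the dual system~\cite[Chapter~10]{Mat}.

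\subsection{A sparse graph that captures unpierced polygons}

The next proposition is a form of the cutting step in~\cite{Rubin}. Its proof works in every Hadamard plane.

\begin{proposition}\label{prop:sparse}
Let $r\ge2$ be an integer and let $P$ be a set of $n\ge r^2$ points in general position. There are a set $N_1$ of $O(r^2\log r)$ points and a set $E$ of $O(n^2r^{-2}\log r)$ pairs from $P$ with the following property. If $S\subseteq P$, $|S|\ge3$ and $\conv(S)\cap N_1=\emptyset$, then all but $O(r\log r)$ edges of $\conv(S)$ join a pair of $E$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of segments spanned by $P$.

\paragraph{Step 1: Schemes.}
Choose at most $r$ segments of $\Sigma$. From each of their endpoints and crossing points, draw vertical \emph{walls} up and down, until they reach a chosen segment or $o$, or go to infinity. This cuts $W$ into $O(r^2)$ open trapezoids. Inside each trapezoid, draw a further wall through every $(\lfloor n/r^2\rfloor+1)$-st point of $P$ from the left. This adds at most $r^2$ walls.

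We call the result a \emph{scheme}. It has $O(r^2)$ walls, and each of its open cells contains at most $n/r^2$ points of $P$. Walls are taken without their endpoints, so they are disjoint from the chosen segments. The \emph{vertices} of the scheme are the endpoints of its segments and walls, together with the points of $P$ on its walls. There are $O(r^2)$ of them.

\paragraph{Step 2: A random scheme that is good for each segment.}
Whether a segment of $\Sigma$ meets an open vertical interval is determined by two pieces of data: the position of the vertical relative to the ends of the segment, and the sides of the segment's line on which the ends of the interval lie. Hence
\begin{equation}\label{eq:traces}
\text{the segments of $\Sigma$ meet $k^{O(1)}$ different subsets of any $k\ge2$ vertical intervals.}
\end{equation}
So this set system and its dual have bounded VC-dimension.

Fix a probability distribution on $\Sigma$. By the theorem of Haussler and Welzl, there are at most $r$ segments such that every open vertical interval disjoint from them is met by a random segment with probability $O(\frac{\log r}r)$. In their scheme, a random segment meets $O(r\log r)$ walls in expectation.

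By the minimax theorem, there is a distribution on schemes under which \emph{every} segment of $\Sigma$ meets at most $C_0r\log r$ walls in expectation, where $C_0$ is an absolute constant. Call a scheme \emph{good} for a segment if the segment meets at most $2C_0r\log r$ of its walls. For each segment, a random scheme is good with probability at least $1/2$.

\paragraph{Step 3: Few schemes suffice.}
Consider the set system on the schemes in which each segment defines the set of schemes that are good for it. By~\eqref{eq:traces}, it has $(kr)^{O(1)}$ traces on any $k$ schemes, so its VC-dimension is $O(\log r)$. A strong $\frac12$-net is a list of $O(\log r)$ schemes that contains a good scheme for every segment.

Let $N_1$ consist of the vertices of these schemes. Let $E$ consist of the pairs of points of $P$ that share an open cell in one of them. Both sets have the stated sizes.

\paragraph{Step 4: Counting the other edges.}
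Suppose that $\conv(S)$ misses $N_1$. Let $s$ be the segment from the leftmost to the rightmost point of $S$, and take a scheme from the list that is good for $s$.

If a wall meets $\conv(S)$, it contains the whole intersection of $\conv(S)$ with its vertical, because its endpoints are outside $\conv(S)$. So it meets $s$. Thus at most $2C_0r\log r$ walls meet the polygon. No point of $S$ lies on a wall, so each wall meets at most two edges.

The line of a chosen segment contains no point of $S$, since its only two points of $P$ belong to $N_1$. So it too meets at most two edges. Every other edge lies inside one open cell, and therefore joins a pair of $E$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Theorem~\ref{thm:main} asserts that one Hadamard plane needs nets of size $\Omega(\eps^{-3/2})$, and that none needs more than a polylogarithmic factor beyond this. We prove it in three stages.
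\begin{enumerate}
\item \emph{Bending one line.} An arbitrarily small local change of the hyperbolic metric puts given collinear points in convex position, and keeps their hull in a prescribed thin strip.
\item \emph{Separating the scales.} We bend the lines of a grid one after another, at rapidly decreasing scales, and count. This gives part (a).
\item \emph{Turning boundary edges inward.} We convert the edges supplied by Proposition~\ref{prop:sparse} into many points inside the convex set. This gives part (b).
\end{enumerate}
Section~\ref{sec:hd} then deduces Theorem~\ref{thm:hd}.

\subsection{Bending one line}

We work in the Klein model, with hyperbolic metric $g_0$. Its lines are the chords of the unit disc.

\begin{proposition}\label{prop:bend}
Let $B$ be a closed hyperbolic disc and $\ell$ a line. Let $A$ be a finite set of at least two points of $\ell$ in the interior of $B$. Let $D$ be a finite union of closed discs in the interior of $B$, with a center on $\ell$ between every two consecutive points of $A$. Let $U$ be an open set containing $\ell\cap B$.

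Then there are compact sets $C\subseteq R\subseteq U\cap B$, with $A\subseteq R$ and $C\cap\ell=\emptyset$, and a smooth function $u$ supported in $D$, as small as we wish in any given $C^k$ norm, such that the following holds in every Hadamard metric that agrees with $e^{2u}g_0$ near $R$:
\begin{enumerate}
\item[(i)] $R$ is convex;
\item[(ii)] for every point $v\notin C$ there is $a\in A$ with $v\notin\conv(A\setminus\{a\})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h$ be a non-zero affine function that vanishes on $\ell$. Let $T$ be the closed hyperbolic $\rho$-neighborhood of $\ell$, with $\rho>0$ so small that $T\cap B\subseteq U$. Put
\[
R=B\cap T\cap\{h\le0\},\qquad u=t\chi h,
\]
where $t>0$ and $\chi\ge0$ is a smooth function, supported in $D$ and positive at the centers of the discs.

In the metric $g_0$, the curves $\partial B$ and $\partial T$ have strictly positive geodesic curvature. For all sufficiently small $t$ this remains true within $B$ in the metric $e^{2u}g_0$. Along $\ell$, viewed as the boundary of $\{h\le0\}$, formula~\eqref{eq:curv} gives the new curvature $t\chi\,\partial_\nu h$. This is non-negative, and it is positive at the centers of the discs.

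Let $g$ be a Hadamard metric as in the statement. Then $R$ is compact, connected and locally convex. A shortest path within $R$ between two of its points is therefore locally a geodesic, so it is the segment between them. This proves (i). It also shows that segments between points of $R$, and hence hulls of subsets of $A$, do not depend on the choice of $g$.

We claim that
\begin{equation}\label{eq:convpos}
\conv(A')\cap\ell=A'\qquad\text{for every }A'\subseteq A.
\end{equation}
Suppose that $v\in\conv(A')\cap\ell$ and $v\notin A'$. Since $v\in\partial R$, the point $v$ is not interior to $\conv(A')$. So it is an inner point of the segment between two points of $A'$. A segment in a convex set that has an inner point on the boundary lies entirely on the boundary. The strictly curved parts of $\partial R$ contain no geodesic arc, so this segment is an arc of $\ell$. But an arc of $\ell$ between two points of $A$ passes through the center of a disc, where its curvature is positive. This contradiction proves~\eqref{eq:convpos}.

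Finally, let $C=\bigcap_{a\in A}\conv(A\setminus\{a\})$. This compact set satisfies (ii) by definition, and it is disjoint from $\ell$ by~\eqref{eq:convpos}.
\end{proof}

We call $C$ the \emph{core} of the line. Any point outside the core can be avoided by giving up a single point of $A$.

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Inside the prescribed disc, choose pairwise disjoint closed hyperbolic discs $B_2,B_3,\ldots$ that converge to a point belonging to none of them. We change the metric separately in the interior of each $B_m$. Fix $m\ge2$.

\medskip\noindent\textbf{Step 1: The grid.}
Choose affine coordinates $(x,y)$ in the Klein model such that the rectangle $[1,m]\times[1,2m^2]$ lies in the interior of $B_m$. Let $P=\{1,\ldots,m\}\times\{1,\ldots,2m^2\}$. Consider the $m^3$ lines
\[
y=ax+b,\qquad a\in\{1,\ldots,m\},\quad b\in\{1,\ldots,m^2\},
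\]
and list them as $\ell_1,\ell_2,\ldots$ in any order. Write $h_i=y-a_ix-b_i$ for the equation of $\ell_i$. The set $A_i=P\cap\ell_i$ has exactly $m$ points.

Between every two consecutive points of $A_i$, place a small closed disc centered on $\ell_i$. We choose these discs inside the interior of $B_m$, pairwise disjoint, and disjoint from all the other lines. Let $D_i$ be the union of the discs on $\ell_i$.

\medskip\noindent\textbf{Step 2: Choosing the scales.}
Set $w_1=\frac1{4m}$. Given $w_i$, apply Proposition~\ref{prop:bend} to $B_m,\ell_i,A_i,D_i$ and the open set
\[
U_i=\{|h_i|<w_i\}\setminus\bigcup_{j\ne i}D_j .
\]
This gives a function $u_i$ and compact sets $C_i\subseteq R_i\subseteq U_i$. The core $C_i$ is compact and misses $\ell_i$, so there is $0<\delta_i\le w_i$ with $|h_i|\ge\delta_i$ on $C_i$. Set $w_{i+1}=\frac{\delta_i}{4m}$ and continue.

Let $u$ be the sum of all the functions $u_i$, over all $m$. Their supports are disjoint. We take the functions belonging to $B_m$ to have $C^{k+m}$ norm at most $\gamma/m$, where $\gamma>0$ is as small as we like. Then $u$ is smooth and small, and $e^{2u}g_0$ is a Hadamard metric. This defines $M_0$. Near $R_i$ the metric agrees with $e^{2u_i}g_0$, so conclusions (i) and (ii) of Proposition~\ref{prop:bend} hold in $M_0$ for every line.

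\medskip\noindent\textbf{Step 3: Overlaps.}
If two of our lines have the same slope, their equations differ by a non-zero integer, so their sets $R_i$ are disjoint. Hence
\begin{equation}\label{eq:overlapR}
\text{every point lies in at most $m$ of the sets $R_i$.}
\end{equation}
The separation of scales gives much more for the cores:
\begin{equation}\label{eq:overlapC}
\text{every point lies in at most two of the sets $C_i$.}
\end{equation}
Indeed, suppose that $v\in C_i\cap C_j\cap C_l$ with $i<j<l$. The three slopes are distinct. In the expression
\[
(a_j-a_l)h_i+(a_l-a_i)h_j+(a_i-a_j)h_l
\]
the terms in $x$ and $y$ cancel, so it is a constant integer. Its absolute value at $v$ is at most $3m\cdot\frac1{4m}<1$, so it is zero. Therefore
\[
\delta_i\le|h_i(v)|\le m\big(|h_j(v)|+|h_l(v)|\big)\le2m\,w_{i+1}=\delta_i/2,
\]
which is impossible.

\medskip\noindent\textbf{Step 4: Counting.}
Let $N$ be a weak $\eps$-net for $P$ in $M_0$, where $\eps\le\frac1{4m^2}$. Since $|P|=2m^3$, the net meets the hull of every set of at least $m/2$ points of $P$.

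By~\eqref{eq:overlapC}, at least $m^3-2|N|$ lines have $C_i\cap N=\emptyset$. Each of them satisfies $|N\cap R_i|>m/2$. Otherwise, for each $v\in N\cap R_i$ we delete from $A_i$ the point supplied by (ii). At least $m/2$ points remain, their hull lies in $R_i$ by (i), and it misses $N$.

Together with~\eqref{eq:overlapR}, this gives
\[
\big(m^3-2|N|\big)\cdot\frac m2\le m|N|,\qquad\text{that is,}\qquad |N|\ge\frac{m^3}4 .
\]
For $\eps\le1/16$, take $m=\lfloor\frac1{2\sqrt\eps}\rfloor\ge\frac1{4\sqrt\eps}$ to obtain $|N|\ge\eps^{-3/2}/256$. For larger $\eps$ the asserted bound is less than $1$.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $P$ be a set of $n$ points in general position. We may assume that $\eps$ is smaller than a suitable absolute constant. Put
\[
\Lambda=\log(1/\eps),\qquad r=\lceil\eps^{-1/2}\rceil,\qquad j=\lceil C_1r\Lambda\rceil,\qquad b=\lfloor\eps n/j\rfloor,
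\]
where $C_1$ is a large absolute constant. If $b=0$, then $n<j/\eps$ and $P$ itself is a net of the required size. So assume that $b\ge1$. Then $n\ge r^2$ and
\begin{equation}\label{eq:nb}
n/b\le2j/\eps=O(\eps^{-3/2}\Lambda).
\end{equation}

\medskip\noindent\textbf{Step 1: Auxiliary objects.}
Take $N_1$ and $E$ from Proposition~\ref{prop:sparse}. Let $N_2\subseteq P$ be a set that meets every intersection of four closed half-planes containing at least $b/2$ points of $P$. By~\eqref{eq:nb} and the theorem of Haussler and Welzl, we can have $|N_2|=O(\eps^{-3/2}\Lambda^2)$.

Halve $P$ repeatedly by verticals that avoid $P$, until every part has at most $b$ points. This gives a binary tree of depth $O(\Lambda)$ with a vertical at each inner node.

On each of these verticals, list by height and with multiplicity its crossings with the segments spanned by $P$. Call every $b^2$-th crossing a \emph{mark}. Each vertical has at most $(n/b)^2=\eps^{-O(1)}$ marks. Any vertical interval that contains $b^2$ of the crossings contains a mark. Coinciding marks are regarded as one.

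\medskip\noindent\textbf{Step 2: Candidates.}
Let $\{z,z^+\}\in E$, with $z$ to the left of $z^+$. Let $L,L'$ be the verticals of two nodes on the path from the root to the leaf of $z$, such that $z,L,L'$ appear in this order from left to right.

Starting from the height of the line $zz^+$ on $L'$, count the marks of $L'$ downward, and also upward. A mark exactly at that height is the first in both directions. For each integer $a\ge0$ and each direction, take the $2^a$-th mark $y$, if it exists. The point where the segment $zy$ crosses $L$ is a \emph{candidate} of the pair.

Each pair has $O(\Lambda^3)$ candidates. With multiplicity, their total number is $O(n^2\Lambda^4/r^2)$. We will prove the following.

\medskip\noindent\emph{Claim. Let $Q\subseteq P$ have exactly $jb$ points, and suppose that $K=\conv(Q)$ misses $N_1\cup N_2$. Then on one of the verticals of the tree, $K$ contains at least $c\,jb^2/\Lambda^6$ candidates, where $c>0$ is an absolute constant.}

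\medskip
The claim implies the theorem. Let $N_3$ consist of every $\lceil c\,jb^2/\Lambda^6\rceil$-th candidate, by height, on each vertical of the tree. Since $jb\le\eps n$, the set $N_1\cup N_2\cup N_3$ is a weak $\eps$-net. By~\eqref{eq:nb},
\[
|N_3|=O\Big(\frac{n^2\Lambda^{10}}{r^2jb^2}\Big)=O\Big(\frac{j\Lambda^{10}}{r^2\eps^2}\Big)=O(\eps^{-3/2}\Lambda^{11}),
\]
and $N_1,N_2$ are smaller. The remaining steps prove the claim.

\medskip\noindent\textbf{Step 3: A random polygon.}
Split $Q$ from left to right into $j$ blocks of $b$ points. Choose one point from each block, uniformly and independently, and let $S$ be the resulting set.

Fix the choices in all blocks but one, and consider their hull. None of its vertices lies in a narrowest wedge of verticals around the remaining block. So the part of the hull in this wedge is empty or is an intersection of four closed half-planes. This part lies in $K$ and misses $N_2$, so it contains fewer than $b/2$ points of $P$. Hence each point of $S$ is a vertex of $\conv(S)$ with probability at least $1/2$.

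It follows that with probability at least $1/3$, the polygon $\conv(S)$ has at least $j/4$ edges. If $C_1$ is large enough, Proposition~\ref{prop:sparse} shows that at least $j/8$ of these edges are in $E$. At least $j/16$ of those lie on the same chain.

Fix such an outcome $S$. We treat the upper chain; for the lower chain, exchange up and down. Let $Z_0$ be the set of left endpoints of these edges. For $z\in Z_0$, let $z^+$ be the next vertex of the chain.

\medskip\noindent\textbf{Step 4: Choosing two verticals.}
We use the following observation twice. If $Z\subseteq S$ and $|Z|>4$, then some node of the tree has $\Omega(|Z|/\Lambda)$ points of $Z$ in each of its two children. To see this, descend from the root, always to the child with more points of $Z$. The leaf we reach meets at most two blocks, so it has at most two points of $Z$. The other points were left behind in $O(\Lambda)$ steps.

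Apply the observation to $Z_0$. Let $L'$ be the vertical of the node obtained, and let $Z_1$ be the part of $Z_0$ in its left child, so $|Z_1|=\Omega(j/\Lambda)$. Each child has at least three points of $S$, and therefore contains a whole block. The $b^2$ segments between these two blocks cross $L'$ inside $K$. So there is a mark $y^*\in K\cap L'$.

For $z\in Z_1$, let $d(z)$ be the number of marks on $L'$ that lie weakly above $y^*$ and weakly below the line $zz^+$. Divide $Z_1$ into the class $d(z)=0$ and the classes $2^a\le d(z)<2^{a+1}$, for $a\ge0$. There are $O(\Lambda)$ classes, so one of them, $Z_2$, has $\Omega(j/\Lambda^2)$ points.

Apply the observation to $Z_2$. Let $L$ be the vertical of the node obtained, and let $Z_3$ be the part of $Z_2$ in its left child. Then $|Z_3|=\Omega(j/\Lambda^3)$. Fix a point $z'\in Z_2$ in the right child. For every $z\in Z_3$, both nodes lie on the path to the leaf of $z$, and $z,L,z',L'$ appear in this order from left to right.

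\medskip\noindent\textbf{Step 5: Turning the edges inward.}
We show that for every $z\in Z_3$, the pair $\{z,z^+\}$ has a candidate in $K\cap L$.

Suppose first that $d(z)=0$. Then $y^*$ lies above the line $zz^+$. On the other hand, $\conv(S)$ meets $L'$ and lies weakly below this line. So the first mark $y$ counted upward from the line lies between two points of $K\cap L'$. The whole segment $zy$ is in $K$, and so is the corresponding candidate.

Now suppose that $2^a\le d(z)<2^{a+1}$. Let $y$ be the $2^a$-th mark counted downward from the line $zz^+$. Counted upward from $y^*$, starting with $1$, the position of $y$ is $d(z)-2^a+1$. Since $z'$ is in the same class as $z$,
\[
1\le d(z)-2^a+1\le2^a\le d(z').
\]
Thus $y$ lies weakly above $y^*$ and weakly below the line $z'z'^+$.

The vertices $z,z',z'^+$ appear in this order on the upper chain. Hence, to the right of $z'$, the line $z'z'^+$ lies weakly below the line $zz'$. So $y$ is also weakly below the line $zz'$. It follows that the segment $zy$ crosses $L$ between the segments $zy^*$ and $zz'$. Both of these segments lie in $K$, so the candidate does too.

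\medskip\noindent\textbf{Step 6: Averaging over the polygon.}
Each child of the node of $L$ has $\Omega(j/\Lambda^3)$ points of $S$. It therefore contains at least $c'jb/\Lambda^3$ points of $Q$, for an absolute constant $c'>0$. Call a node \emph{balanced} if both its children contain that many points of $Q$. If there are $t\ge1$ balanced nodes, then $t+1$ of their children are pairwise disjoint. As $|Q|=jb$, we get $t=O(\Lambda^3)$.

Call a pair of $E$ \emph{useful} if it has a candidate in $K$ on the vertical of a balanced node. This notion does not depend on $S$. By Steps 3--5, with probability at least $1/3$ the set $S$ contains $\Omega(j/\Lambda^3)$ useful pairs. A given pair is contained in $S$ with probability at most $1/b^2$. So there are $\Omega(jb^2/\Lambda^3)$ useful pairs, and one of the $O(\Lambda^3)$ balanced nodes accounts for $\Omega(jb^2/\Lambda^6)$ of them. This proves the claim.
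\end{proof}

\subsection{An application to the Hadwiger-Debrunner numbers}\label{sec:hd}

The passage between weak nets and the $(p,q)$ property follows~\cite{AK,KST}. We include the argument in order to check it in a Hadamard plane and to keep track of the dependence on $q$.

\begin{proof}[Proof of Theorem~\ref{thm:hd}]
\emph{Lower bound.}
A family consisting of $q$ sets with a common point and $p-q$ distinct points outside them has the $(p,q)$ property and needs $p-q+1$ piercing points.

For the other term, take the set $P$ given by Theorem~\ref{thm:main}(a) for $\eps=q/p$. Consider the hulls of all subsets of $P$ of size at least $\eps|P|$. If there are fewer than $p$ hulls, add some large discs containing $P$. Any $p$ members have at least $q|P|$ incidences with $P$, so the family has the $(p,q)$ property. Every piercing set of this family is a weak $\eps$-net for $P$.

\medskip\noindent\emph{Upper bound.}
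Let $\F$ be a finite family of non-empty compact convex sets in $M$ with the $(p,q)$ property. We may assume that $|\F|\ge4p$. Put
\[
\eps=\frac q{24e}\;p^{-1-\frac1{q-2}} .
\]
Call a probability distribution on $\F$ \emph{spread} if no member has weight above $\frac1{4p}$. We claim that for every spread distribution, some point lies in a random member with probability greater than $\eps$.

Suppose not. Fix a point $o$, and sample $K_1,\ldots,K_{2p}$ independently. Call a pair of indices $\{i,l\}$ \emph{bad} if $K_i=K_l$, or if $K_i\cap K_l$ is non-empty and its point nearest to $o$ lies in at least $q-2$ of the other sampled sets. Since $q\le3(q-2)$, a pair is bad with probability at most
\[
\frac1{4p}+\binom{2p}{q-2}\eps^{q-2}\le\frac1{4p}+\Big(\frac{2ep\,\eps}{q-2}\Big)^{q-2}\le\frac1{2p}.
\]
So some outcome has at most $p$ bad pairs. Deleting one index from each of them leaves at least $p$ distinct sets, and $q$ of these have a common point.

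Let $v$ be the point of their intersection nearest to $o$. Apply Helly's theorem to the $q$ sets and the open ball around $o$ whose boundary passes through $v$. It shows that $v$ is already the nearest point to $o$ in the intersection of two of the sets. (If $v=o$, any two will do.) These two sets form a bad pair, a contradiction. The claim follows.

Only finitely many points need to be considered, one for each intersection pattern of $\F$. By the minimax theorem, there is a finitely supported probability measure $\mu$ on $M$ such that the average of $\mu(K)$ exceeds $\eps$ under every spread distribution. We may take its weights to be rational, and so regard it as a multiset.

Fewer than $4p$ members of $\F$ have $\mu(K)<\eps$, since otherwise the uniform distribution on those members would be spread. We pierce them one by one, and pierce all the other members by a weak $\eps$-net for $\mu$. Hence
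\[
\HD_M(p,q)\le4p+f_M(\eps),
\]
and Theorem~\ref{thm:main}(b) gives the stated bound. Finally, $p^{1/(q-2)}=O(1)$ when $q\ge\log p$, and $p-q+1>p/2$ when $q\le p/2$. This gives the last assertion.
\end{proof}

\end{document}
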